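\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\e}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\title{Optimality and nondegeneracy of the hexagonal honeycomb\\
for the fractional perimeter when $s$ is close to $1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study partitions of the plane into cells of unit area, where the cost
of a cell is its fractional perimeter of order $s$. We show that for $s$
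near $1$ the regular hexagonal honeycomb is optimal, is the only optimal
periodic tiling, and is nondegenerate. The cells are arbitrary measurable
sets, and the range of $s$ does not depend on their number.
\end{abstract}

\section{Introduction}

This paper is devoted to the honeycomb problem for the fractional
perimeter: how should the plane be divided into cells of unit area so that
the average cost of a cell is least? For the classical perimeter the answer
is the regular hexagonal tiling, by a theorem of Hales \cite{H}. In the
nonlocal case optimal partitions are known to exist. To our knowledge,
however, they have not been identified for any value of the fractional
parameter, even among tilings by the translates of one set.

We solve the problem when the parameter is near $1$. The strategy is the one
that Fall and Valdinoci \cite{FV} applied to the ground states of
$(-\Delta)^su+u=u^p$. Estimates that are uniform in $s$ give convergence to
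the solution of the local problem, and the nondegeneracy of that solution
then yields uniqueness for the nearby nonlocal problems.

We now describe the setting. For $s\in(0,1)$ and measurable
$A,B,E\subset\R^2$, let
$$
K(z):=\frac{1-s}{2}\,|z|^{-2-s},\qquad
L(A,B):=\int_A\int_B K(x-y)\,dy\,dx,\qquad P_s(E):=L(E,E^c).
$$
This is the fractional perimeter of \cite{CRS}, normalized so that it tends
to the classical perimeter $P$ as $s\to1$. We denote by $H$ a regular
hexagon of unit area, and we measure the distance of a set from this shape by
$$
\alpha(E):=\min\Big\{1,\ \inf\big\{|E\sd H'|:\ H'
\text{ is a regular hexagon of unit area}\big\}\Big\}.
$$
Our first result states that the honeycomb is optimal and nondegenerate.

\begin{Theorem}\label{th:main}
There exist $s_0\in(0,1)$ and $\kappa>0$ with the following property. If
$s\in(s_0,1)$, $N\ge1$, and $E_1,\dots,E_N\subset\R^2$ are disjoint
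measurable sets of finite area, then
\begin{equation}\label{main}
\sum_{i=1}^N P_s(E_i)+P_s\Big(\bigcup_{i=1}^N E_i\Big)\ \ge\
P_s(H)\sum_{i=1}^N\min\{1,|E_i|\}\,\big(1+\kappa\,\alpha(E_i)^2\big).
\end{equation}
\end{Theorem}

The second term on the left is the cost of the exterior cell. It cannot be
dropped, as a family of discs shows. Area-preserving shears of the honeycomb
show that the exponent $2$ cannot be lowered.

The second result concerns uniqueness.

\begin{Theorem}\label{th:uniq}
Let $s\in(s_0,1)$, let $\Lambda$ be a lattice, and let $E_1,\dots,E_N$ be
sets of unit area whose $\Lambda$-translates partition the plane up to a
null set. Then
$$
\frac1N\sum_{i=1}^N P_s(E_i)\ge P_s(H).
$$
Equality holds if and only if the partition is the regular hexagonal
honeycomb, up to a rigid motion and null sets.
\end{Theorem}

We also obtain the asymptotic shape of large isoperimetric clusters.

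\begin{Corollary}\label{cor}
Let $s\in(s_0,1)$, and let $m_s(N)$ be the infimum of the left side of
\eqref{main} over all families of $N$ disjoint sets of unit area. Then
$$NP_s(H)\le m_s(N)\le NP_s(H)+CN^{1-s/2},$$
and every minimizer satisfies $\sum_i\alpha(E_i)^2\le CN^{1-s/2}$, with
an absolute constant $C$.
\end{Corollary}

For the classical perimeter, optimality and uniqueness are due to Hales
\cite{H}, and quantitative versions appear in \cite{CM,CDM}. For $P_s$,
Colombo and Maggi \cite{CoM} proved the existence and partial regularity of
minimizing clusters. Cesaroni and Novaga \cite{CN1} showed that, for $s$
close to $1$, planar minimizing clusters blow up at their singular points to
three sectors of $120^\circ$. The existence of optimal periodic tilings was
studied in \cite{CN2} and by Cesaroni, Fragal\`a and Novaga \cite{CFN}, who
discuss whether the regular hexagon is optimal among lattice tilings. The
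case $N=1$ of Theorem \ref{th:uniq} answers this for $s>s_0$. For some other
radial kernels, regular polygons fail to be optimal even among polygons
\cite{BBF}. Our $s_0$ is not explicit, and the range $s\le s_0$ is left open.

Two difficulties do not arise in \cite{FV}. First, the number of cells is
arbitrary, so compactness can only be used locally and defects must be
counted. Here we follow Hales in correcting the cost of each cell by terms
that cancel across the edges, but we need a new, nonlocal correction.
Second, the fractional curvature of a hexagon is unbounded at its vertices,
and we have no differentiability of minimizers at the triple junctions. We
handle this with a Hardy inequality for arbitrary measurable perturbations
of an edge. Its proof uses the nonlocal calibrations of Cabr\'e \cite{Ca}
and Pagliari \cite{Pa}. The penalization that produces the term $\alpha^2$
is inspired by \cite{CL}. For other limiting arguments as $s\to1$, see
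\cite{CV,FFMMM}.

Section \ref{S2} contains uniform estimates for almost minimal partitions.
In Section \ref{S3} we prove the nondegeneracy of a single hexagonal cell.
Section \ref{S4} recalls Hales' inequality and introduces a penalized
problem on a torus. Section \ref{S5} counts the defects of its minimizers
and completes the proofs.

\section{Preliminaries}\label{S2}

\subsection{Uniform estimates and asymptotics}

We always assume $s\ge1/2$, and $C,c$ denote positive absolute constants.
We put $c_*:=\sqrt[4]{12}=1.861\ldots$, so that $P(H)=2c_*$. The side of $H$
has length $0.620\ldots$.

Let $P_s(E;U):=L(E\cap U,U\setminus E)$. We use the following known facts
\cite{BBM,Da,ADM,FS}, in which $U$ is bounded, open and convex, and
$s_j\to1$.
\begin{itemize}
\item[(A)] If $P_{s_j}(E_j;U)$ is bounded, then a subsequence of $E_j$
converges in $L^1(U)$. If $E_j\to E$ in $L^1(U)$, then
$P(E;U)\le\liminf_j P_{s_j}(E_j;U)$.
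\item[(B)] If $P(E;U)<\infty$, then $P_{s_j}(E;U)\to P(E;U)$ and
$P_s(E;U)\le C_U\,P(E;U)$.
\item[(C)] $P_s(E)\ge c\,|E|^{1-s/2}$ for every set of finite area.
\end{itemize}

A \emph{partition} is a measurable map $u:\R^2\to\N$. Its values are called
\emph{labels}, and $E_a:=\{u=a\}$. We set
$$
J(u;A,B):=\int_A\int_B\one_{\{u(x)\ne u(y)\}}K(x-y)\,dy\,dx,\qquad
\cE(u;B):=J(u;B,B)+2J(u;B,B^c).
$$
Note that $J(u;B,B)=\sum_aP_s(E_a;B)$. We call $u$ \emph{almost minimal} if
\begin{equation}\label{am}
\cE(u;B)\le\cE(v;B)+20\,|\{u\ne v\}|
\end{equation}
whenever $B$ is a disc of radius at most $1$ and $v=u$ outside $B$. For
$r\le1$, the partition $u(x_0+r\,\cdot)$ then satisfies \eqref{am} with
$20r^s$ in place of $20$, in discs of radius at most $1/r$. Taking $v$
constant in $B$ gives
\begin{equation}\label{upper}
\cE(u;B_r(x))\le Cr^{2-s}\qquad\text{for } r\le1 .
\end{equation}

Given partitions $u$ and $w$, let $u_\rho$ be equal to $w$ in $B_\rho$ and
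to $u$ outside. If $w(x)\ne u(y)$, then $w(x)\ne u(x)$ or $u(x)\ne u(y)$.
Hence
\begin{equation}\label{glue}
\cE(u_\rho;B_\rho)-\cE(u;B_\rho)\le J(w;B_\rho,B_\rho)-J(u;B_\rho,B_\rho)
+2L(\{u\ne w\}\cap B_\rho,B_\rho^c).
\end{equation}
The last term is estimated by
$L(A\cap B_\rho,B_\rho^c)\le C(1-s)\int_{A\cap B_\rho}(\rho-|x|)^{-s}dx$,
which implies
\begin{equation}\label{avg}
\int_0^rL(A\cap B_\rho,B^c_\rho)\,d\rho\le Cr^{1-s}|A\cap B_r| .
\end{equation}

The first lemma is a version of the infiltration lemma of \cite{CoM} that
is uniform in $s$ and in the number of cells.

\begin{Lemma}\label{lem:inf}
There is $\theta>0$ with the following property. Let $u$ be almost minimal,
let $r\le1$, and let $S$ be a set of one, two or three labels. If
$|\{u\notin S\}\cap B_r(x)|\le\theta r^2$, then $u\in S$ a.e.\ in
$B_{r/2}(x)$.
\end{Lemma}

\begin{proof}
We may assume $x=0$ and $r=1$. Let $A:=\{u\notin S\}\cap B_\rho$ and
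$m(\rho):=|A|$. Giving the label $a\in S$ to all of $A$, we obtain from
\eqref{am} that $L(A,E_a)\le L(A,B_\rho^c)+10m(\rho)$. Summing over $S$ and
using (C),
$$c\,m(\rho)^{1-s/2}\le P_s(A)\le4L(A,B^c_\rho)+30m(\rho).$$
If $\theta$ is small, the last term can be absorbed, and so
$m(\rho)^{3/4}\le CL(A,B_\rho^c)$. By \eqref{avg}, the numbers
$m_k:=m(2^{-1}+2^{-k-1})$ satisfy $m_{k+1}\le(C2^km_k)^{4/3}$. Therefore
$m_k\to0$ if $m_0\le\theta$ and $\theta$ is small.
\end{proof}

For an almost minimal $u$, we replace $E_a$ by the open set of points near
which $u=a$ a.e. This changes $E_a$ by a null set, as one sees by applying
Lemma \ref{lem:inf} at density points.

A \emph{model} is a partition $(Z_a)$ of the plane into one cell, two
half-planes, or three sectors of opening $2\pi/3$. In the last case we call
it a \emph{propeller}, and the common vertex is its \emph{centre}.

\begin{Lemma}\label{lem:flat}
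For every $\eta>0$ there are $r_\eta\in(0,1)$ and $s_\eta<1$ with the
following property. If $s>s_\eta$, $u$ is almost minimal, $x\in\R^2$ and
$r\le r_\eta$, then there is a model $(Z_a)$ such that
\begin{equation}\label{flat}
E_a\cap B_r(x)\subset\{\operatorname{dist}(\cdot,Z_a)\le\eta r\}
\quad\text{for every label }a .
\end{equation}
In particular, only the labels of the model occur in $B_r(x)$.
\end{Lemma}

\begin{proof}
Suppose that the claim fails along sequences $s_j\to1$ and $r_j\to0$. Let
$u_j$ be the corresponding partitions, rescaled so that $B_{r_j}(x_j)$
becomes $B_1$. Order the labels so that $\int_{E^j_a}e^{-|x|}dx$ is
nonincreasing in $a$. For each $R$ we have $|E_a^j\cap B_R|\le C_R/a$. By
(C) and \eqref{upper}, also
$$c\sum_a|E_a^j\cap B_R|^{1-s_j/2}\le J(u_j;B_R,B_R)+L(B_R,B_R^c)\le C_R .$$
Thus $\sum_{a>k}|E^j_a\cap B_R|\le C_Rk^{-1/4}$. By (A), a subsequence
converges locally in measure to a partition $u_\infty$ of locally finite
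total perimeter.

We claim that $u_\infty$ minimizes perimeter. Let $w$ be a partition of
locally finite total perimeter with $w=u_\infty$ outside $B_{\rho_0}$, and
let $\rho_0<\rho_1<\rho_2$. We can choose $\rho(j)\in(\rho_1,\rho_2)$ so
that the last term of \eqref{glue}, with $u=u_j$, tends to zero. Indeed,
the part of $\{u_j\ne w\}$ in $B_{\rho_0}$ contributes $O(1-s_j)$, and
\eqref{avg} applies to the rest. Then \eqref{am}, \eqref{glue}, (A) and (B)
give
$$\sum_aP(\{u_\infty=a\};B_{\rho_1})\le\sum_aP(\{w=a\};B_{\rho_2}).$$
Letting $\rho_2\downarrow\rho_1$ proves the claim.

It is classical that such a minimizer is a model, and we recall why. It is
locally finite \cite{MT}, and its interface $\Gamma_\infty$ consists of
straight edges meeting in threes at $120^\circ$ \cite[Chapter 30]{M}. The
ratio $\mathcal H^1(\Gamma_\infty\cap B_r(y))/r$ is nondecreasing. Its limit
at infinity is at most $3$, because blow-downs are minimizing cones, hence
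models. If there is a vertex $y$, the ratio is constant and $u_\infty$ is a
cone. Otherwise $\Gamma_\infty$ is a union of disjoint lines, and there is
at most one of them.

Finally, for $y\in B_1$, let $S$ be the set of labels that $u_\infty$ takes
in $B_\eta(y)$. For large $j$, independently of $y$, Lemma \ref{lem:inf}
gives $u_j\in S$ a.e.\ in $B_{\eta/2}(y)$. So \eqref{flat} holds for $u_j$,
which is a contradiction.
\end{proof}

\begin{Lemma}\label{lem:sector}
For every $\e>0$ there is $\eta>0$ such that the following holds for $s$
close to $1$. Let $S$ be a sector of opening $2\pi/3$ with vertex $0$, and
let $|(E\sd S)\cap B_r|\le\eta r^2$. Then, for some $\rho\in(r/4,r/2)$,
$$P_s\big((S\cap B_\rho)\cup(E\setminus B_\rho)\big)\le P_s(E)+\e r^{2-s}.$$
\end{Lemma}

\begin{proof}
Let $r=1$ and $\e<1$. By \eqref{glue}, the change of $P_s$ is at most
$$P_s(S;B_\rho)-P_s(E;B_\rho)+L((E\sd S)\cap B_\rho,B_\rho^c).$$
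By \eqref{avg}, the last term is at most $C\eta/\e$ for some
$\rho\in(\frac12-\frac\e8,\frac12)$. By (B), the first term is at most
$1+\e/8$. By (A) and a contradiction argument,
$P_s(E;B_{1/2-\e/8})\ge1-\e/2$ if $\eta$ and $1-s$ are small.
\end{proof}

\subsection{The network of an almost minimal partition}

Let $\Gamma:=\R^2\setminus\bigcup_aE_a$. A \emph{vertex} is a point in the
closure of three cells. An \emph{edge} is a component of $\Gamma$ minus the
vertices, and a \emph{face} is a component of some $E_a$.

\begin{Lemma}\label{lem:net}
Let $\eta$ be smaller than an absolute constant, let $s>s_\eta$, and let $u$
be almost minimal.
\begin{enumerate}
\item[(i)] If $v$ is a vertex and $r\le r_\eta$, then \eqref{flat} holds in
$B_r(v)$, with $3\eta$ in place of $\eta$, for a propeller centred at $v$.
There is no other vertex in $B_{r_\eta}(v)$.
\item[(ii)] If $x\in\Gamma$, $r\le r_\eta$, and $B_r(x)$ contains no vertex,
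then in $B_{r/20}(x)$ the partition is the image of two half-planes under a
homeomorphism that moves points by at most $C\eta r$. Each edge is a simple
curve separating two different labels, and exactly three edges end at each
vertex.
\item[(iii)] Different faces with the same label are at distance at least
$r_\eta/2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) A point within $\eta r$ of all three sectors of a propeller is within
$2\eta r$ of its centre. This gives the first claim. It also shows that
every vertex in $B_r(v)$ lies in $B_{C\eta r}(v)$ for all $r\le r_\eta$,
which gives the second.

(ii) Suppose that the model in $B_r(x)$ is a propeller with centre
$p\in B_{r/2}(x)$. Its three labels occur in $B_{3\eta r}(p)$, so the model
in $B_{r/2}(p)$ is a propeller with centre within $C\eta r$ of $p$.
Iterating, we find a vertex within $C\eta r$ of $p$.

Consequently, if $x\in\Gamma$ and $B_r(x)$ contains no vertex, only two
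labels occur in $B_{r/4}(x)$, and there $\Gamma$ is within $C\eta r$ of a
line. Conversely, this line is within $C\eta r$ of $\Gamma$, since the two
labels lie on its two sides. The same holds at all smaller scales, so
Reifenberg's theorem (see \cite{DDT}) provides the homeomorphism. Near a
vertex, (i) and these charts show that each dyadic annulus is crossed by
exactly one arc for each pair of labels. These arcs join into three edges
that end at the vertex.

(iii) Let $x\in E_a$. Let $Q_r(x)$ be the set of points of $Z_a\cap B_r(x)$
at distance more than $\eta r$ from $Z_a^c$, where $(Z_a)$ is the model in
$B_r(x)$. This is a convex subset of $E_a$, and it contains a disc of radius
$r/20$ inside $B_{r/4}(x)$. By \eqref{flat}, it meets every disc of radius
at least $r/40$ contained in $E_a\cap B_r(x)$. So $Q_r(x)$ meets
$Q_{r/2}(x)$, and hence every $Q_r(x)$ lies in the face of $x$. Likewise,
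$Q_{r_\eta}(x)$ meets $Q_{r_\eta}(x')$ whenever $x'\in E_a$ and
$|x-x'|\le r_\eta/2$.
\end{proof}

We stress that neither the rectifiability of the edges nor the existence of
their tangents at the vertices will be used.

\section{Nondegeneracy}\label{S3}

\subsection{Preliminary observations}

We begin with straight hexagons. Let $\zeta:=e^{i\pi/3}$. The edge vectors
of a hexagon $\Pi$ near $H$ can be written as
$\sum_{j=1}^5\xi_j\zeta^{jk}$, for $k=0,\dots,5$. We put
$$\beta(\Pi):=|(\xi_2,\dots,\xi_5)|/|\xi_1| .$$
The vertices of $\Pi$ are within $C\beta(\Pi)$ of those of a regular hexagon.

\begin{Lemma}\label{lem:poly}
If $s$ is close to $1$ and the vertices of $\Pi$ are close to those of $H$,
then
$$P_s(\Pi)\ge P_s(H)\,|\Pi|^{1-s/2}+c\,\beta(\Pi)^2 .$$
\end{Lemma}

\begin{proof}
Since $\Delta|z|^{-s}=s^2|z|^{-2-s}$, the divergence theorem gives
$$P_s(\Pi)=\frac{1-s}{2s^2}\int_{\partial\Pi}\int_{\partial\Pi}
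\frac{\nu(x)\cdot\nu(y)}{|x-y|^s},$$
where $\nu$ is the outer normal. A side of length $\ell$, paired with
itself, contributes $\ell^{2-s}/(s^2(2-s))$. A pair of different sides
contributes $1-s$ times a function of the vertices that is bounded in $C^3$,
uniformly in $s$. So $P_s\to P$ in $C^3$ as functions of the vertices.

The function $f_s:=\log P_s(\Pi)-(1-s/2)\log|\Pi|$ is invariant under
similarities, so we may take $\xi_1=1$. By cyclic relabelling, it is also
invariant under $\xi_j\mapsto\zeta^{j-1}\xi_j$. Hence its gradient vanishes
at $\xi_2=\dots=\xi_5=0$. It remains to check that the Hessian of $f_1$ is
positive definite there.

The sides have lengths $|1+\epsilon_k|$, where
$\epsilon_k=\sum_{j\ge2}\xi_j\zeta^{(j-1)k}$, and the area is
$\frac32\sum_j\cot(\pi j/6)|\xi_j|^2$. Up to third-order terms,
$$
\frac{P(\Pi)}6=1+\frac14|\xi_2|^2+\frac14|\xi_3-\bar\xi_5|^2
+\frac12(\operatorname{Im}\xi_4)^2,\qquad
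\frac{2|\Pi|}{3\sqrt3}=1+\frac13|\xi_2|^2-\frac13|\xi_4|^2-|\xi_5|^2 .
$$
The quadratic part of $2f_1$ is therefore
$$\tfrac16|\xi_2|^2+\tfrac12|\xi_3-\bar\xi_5|^2+(\operatorname{Im}\xi_4)^2
+\tfrac13|\xi_4|^2+|\xi_5|^2,$$
which is positive definite.
\end{proof}

Next we perturb one side. For a segment $e$ of length $\ell$, we use
coordinates $(t,y)$ in which $e=[0,\ell]\times\{0\}$, and we set
$$d:=\min\{t,\ell-t\},\qquad D_e:=\{|y|<d/10\},\qquad\Sigma_e:=\{y<0\}.$$
Thus $D_e$ is a thin rhombus with diagonal $e$. Let
$$\langle f,g\rangle:=\frac12\iint(f(p)-f(q))(g(p)-g(q))K(p-q)\,dp\,dq,$$
so that $P_s(E)=\langle\one_E,\one_E\rangle$.

\begin{Lemma}\label{lem:hardy}
Let $\ell\in[0.6,0.63]$. Let $\omega=\one_{A_+}-\one_{A_-}$, where
$A_+\subset D_e\setminus\Sigma_e$ and $A_-\subset D_e\cap\Sigma_e$ have
finite $P_s$. Put
$$X:=\int|\omega|\,|y|\,W,\qquad W:=\frac{\ell^2d^{1-s}}{4t^2(\ell-t)^2},
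\qquad\phi(t):=\int|\omega(t,y)|\,dy .$$
If $s$ is close to $1$, then
\begin{equation}\label{hardy}
2\langle\one_{\Sigma_e},\omega\rangle+\langle\omega,\omega\rangle\ge0.9\,X,
\end{equation}
and
\begin{equation}\label{Xlow}
X\ge\frac1{16}\int_0^\ell\phi^2d^{-1-s}\,dt,\qquad
X\ge7.5\Big(\int\omega\Big)^2 .
\end{equation}
\end{Lemma}

\begin{proof}
Write $\Sigma=\Sigma_e$. The left side of \eqref{hardy} equals
$$\big[P_s(A_+)-2L(A_+,\Sigma)\big]+\big[P_s(A_-)-2L(A_-,\Sigma^c)\big]
+2L(A_+,A_-).$$
By symmetry it suffices to bound the first bracket, which equals
$L(A_+,\Sigma^c\setminus A_+)-L(A_+,\Sigma)$.

We use a foliation by half-ellipses. Let $\psi(t):=\sqrt{t(\ell-t)}$. Define
$\varphi:=y/\psi(t)$ on $\{0<t<\ell,\ y>0\}$, $\varphi:=0$ on $\Sigma$, and
$\varphi:=+\infty$ elsewhere. For the kernel $K_\epsilon:=K\one_{\{|z|>\epsilon\}}$,
with $L_\epsilon$ defined accordingly, we have
\begin{equation}\label{cal}
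L_\epsilon(A_+,\Sigma^c\setminus A_+)-L_\epsilon(A_+,\Sigma)\ge
\int_{A_+}\int_{\R^2}\operatorname{sign}(\varphi(q)-\varphi(p))\,
K_\epsilon(p-q)\,dq\,dp,
\end{equation}
because the integral over $A_+\times A_+$ vanishes by antisymmetry.

Fix $p=(t,y)\in A_+$ and let $\lambda:=\varphi(p)$. Let
$U:=\{\varphi<\lambda\}$, and let $U'$ be the half-plane below the tangent
line to the graph of $\lambda\psi$ at $p$. Since $U'$ is bounded by a line
through $p$, the inner integral in \eqref{cal} equals
$2\int_{U'\setminus U}K_\epsilon-2\int_{U\setminus U'}K_\epsilon$. Moreover,
$$|\lambda\psi'(t)|\le\frac y{2d}\le\frac1{20},\qquad
-\lambda\psi''(t)=yW d^{s-1},\qquad W\ge\frac14d^{-1-s}.$$

The set $U\setminus U'$ is a wedge in $\Sigma$. At abscissa $t+h$ it is empty
if $|h|<d$, and it has height at most $|h|y/(2d)$ otherwise. Hence
$$\int_{U\setminus U'}K(p-q)\,dq\le C(1-s)\,y\,d^{-1-s}\le C(1-s)\,yW .$$
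For $|h|\le d/100$, the gap between the tangent and the graph is at least
$0.97\,yWd^{s-1}h^2/2$. The points of this gap are within $1.002|h|$ of $p$.
Therefore
$$2\int_{U'\setminus U}K(p-q)\,dq\ge0.96\,yWd^{s-1}(1-s)\int_0^{d/100}h^{-s}dh
=0.96\cdot100^{s-1}\,yW .$$
Letting $\epsilon\to0$ in \eqref{cal}, by monotone convergence in each term,
gives \eqref{hardy}.

Let $\phi_\pm(t)$ be the lengths of the vertical sections of $A_\pm$. Then
$$\int|\omega||y|\,dy\ge\tfrac12(\phi_+^2+\phi_-^2)
\ge\max\big\{\tfrac14\phi^2,\ \tfrac12(\phi_+-\phi_-)^2\big\}.$$
This gives the first inequality in \eqref{Xlow}. For the second, note that
$W\ge3.9/\ell^2$ when $s$ is close to $1$. This follows from
$W\ge4d^{1-s}/\ell^2$ if $d\ge\ell/100$, and from $W\ge d^{-1-s}/4$
otherwise. By the Cauchy--Schwarz inequality,
$X\ge3.9\,(\int\omega)^2/(2\ell^3)\ge7.5(\int\omega)^2$.
\end{proof}

\subsection{The inequality for almost hexagonal cells}

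Let $H_e$ be the regular hexagon with side $e$ that lies in $\Sigma_e$. For
a bounded function $\omega$, we define
$$
h_e(t):=2\int_{\Sigma_e\setminus H_e}K\big((t,0)-q\big)\,dq,\qquad
\mu:=\Big(1-\frac s2\Big)P_s(H),\qquad
T_e(\omega):=\int_{D_e}(\mu-h_e)\,\omega .
$$
Here $h_e$ is the fractional curvature of $H_e$ along $e$. It satisfies
$0\le h_e\le C(1-s)d^{-s}$, and it is invariant under the symmetries of
$D_e$. Also, $\mu\to c_*$ as $s\to1$.

\begin{Proposition}\label{prop:cell}
There is $\delta_0>0$ such that the following holds for $s$ close to $1$.
Let $\Pi$ be a hexagon whose vertices are within $\delta_0$ of those of $H$.
Let $E$ satisfy $P_s(E)<\infty$, $||E|-1|\le\delta_0$ and
$E\sd\Pi\subset\bigcup_eD_e$, where $e$ runs over the sides of $\Pi$. Put
$\omega_e:=(\one_E-\one_\Pi)\one_{D_e}$, and let $X_e$ be the corresponding
quantity of Lemma \ref{lem:hardy}. Then
$$P_s(E)+\sum_eT_e(\omega_e)\ge P_s(H)\min\{1,|E|\}+c\,\alpha(E)^2
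+\frac14\sum_eX_e .$$
\end{Proposition}

\begin{proof}
Let $X:=\sum_eX_e$ and $\beta:=\beta(\Pi)$, and choose $\Sigma_e\supset\Pi$.
We expand $\langle\one_E,\one_E\rangle$, writing
$\one_\Pi=\one_{\Sigma_e}-\one_{\Sigma_e\setminus\Pi}$ in the term linear in
$\omega_e$. This gives
\begin{equation}\label{exp}
\begin{split}
P_s(E)=P_s(\Pi)&+\sum_e\Big(2\langle\one_{\Sigma_e},\omega_e\rangle
+\langle\omega_e,\omega_e\rangle+\int k_e\,\omega_e\Big)\\
&-\sum_{e\ne e'}\iint\omega_e(p)\,\omega_{e'}(q)K(p-q)\,dp\,dq,
\end{split}
\end{equation}
where $k_e(p):=2\int_{\Sigma_e\setminus\Pi}K(p-q)\,dq$.

A point of $D_e$ is at distance at least $cd$ from $\Sigma_e\setminus\Pi$,
so $|\nabla k_e|\le C(1-s)d^{-1-s}$ in $D_e$. The set $\Pi\sd H_e$ is covered
by two wedges of angle $C\beta$ at the endpoints of $e$, and by a set of area
$C\beta$ at distance at least $c$ from $e$. Hence, in $D_e$,
$$|k_e-h_e|\le C(1-s)\big(|y|\,d^{-1-s}+\beta\,d^{-s}\big).$$
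By \eqref{Xlow} and the Cauchy--Schwarz inequality,
$\int|\omega_e|\,d^{-s}\le CX_e^{1/2}$. It follows that
$$\int|k_e-h_e|\,|\omega_e|\le C(1-s)(X_e+\beta^2).$$

For $p\in D_e$ and $q\in D_{e'}$ we have $|p-q|\ge c(d+d')$, with the
obvious notation. By Hilbert's inequality and \eqref{Xlow}, each double
integral in \eqref{exp} is bounded in absolute value by
$$C(1-s)\iint\frac{\phi_e(t)\,d^{-(1+s)/2}\ \phi_{e'}(t')\,d'^{-(1+s)/2}}{d+d'}
\,dt\,dt'\le C(1-s)X .$$
Let $x:=\sum_e\int\omega_e=|E|-|\Pi|$. Lemmas \ref{lem:poly} and
\ref{lem:hardy} now give, for $s$ close to $1$,
$$P_s(E)+\sum_eT_e(\omega_e)\ge P_s(H)|\Pi|^{1-s/2}+\mu x+0.85X+c\beta^2 .$$

Since $P(H)/8<0.47$, Taylor's formula yields
$$P_s(H)|\Pi|^{1-s/2}\ge P_s(H)+\mu(|\Pi|-1)-\tfrac12(|\Pi|-1)^2 .$$
By \eqref{Xlow} we have $x^2\le0.8X$, and so
$$\tfrac12(|\Pi|-1)^2\le3(|E|-1)^2+0.6x^2\le3(|E|-1)^2+\tfrac12X .$$
Both $\mu$ and $P_s(H)-\mu$ are close to $c_*>1.8$. Therefore
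$$P_s(E)+\sum_eT_e(\omega_e)\ge P_s(H)\min\{1,|E|\}+\big||E|-1\big|
+0.35X+c\beta^2 .$$
To conclude, we observe that
$\alpha(E)\le C\big(X^{1/2}+\beta+||E|-1|\big)$.
\end{proof}

We now apply this to the faces of an almost minimal partition, whose edges
might spiral out of the rhombi near the vertices. Let $e$ be an oriented arc
whose chord $\bar e$ has length in $[0.6,0.63]$. Let $w_e$ be the winding
number of the closed curve formed by $e$ and the reversed chord, and let
$\Omega_e$ be its truncation to $[-1,1]$. We define
$$T(e):=T_{\bar e}(\Omega_e).$$
This quantity depends only on $e$, and \emph{it changes sign when $e$ is
reversed}.

A closed curve with marked points is \emph{$\delta$-hexagonal} if it has six
marked points, these lie within $\delta$ of the consecutive vertices of a
regular hexagon of unit area, and each arc lies within $\delta$ of the
corresponding side. A face is $\delta$-hexagonal if it is a Jordan domain
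whose boundary, marked at the vertices, has this property. Boundaries are
oriented with the face on the left.

\begin{Proposition}\label{prop:face}
There is an absolute constant $c_1>0$ with the following property. For every
$r_*>0$ there is $\delta>0$ such that, if $s$ is close to $1$ and $F$ is a
$\delta$-hexagonal face of an almost minimal partition, then there are radii
$r_v\in[0,r_*]$, one for each vertex $v$ of $F$, for which
\begin{equation}\label{face}
P_s(F)+\sum_{e\subset\partial F}T(e)\ge P_s(H)\min\{1,|F|\}
+c_1\alpha(F)^2+c_1\sum_vr_v^{2-s}.
\end{equation}
Moreover, if $e$ joins $v$ to $v'$, then $w_e=\Omega_e$ outside
$\overline{B}_{r_v}(v)\cup\overline{B}_{r_{v'}}(v')$, and $w_e=0$ outside the
union of these discs and $\overline{D_{\bar e}}$.
\end{Proposition}

\begin{proof}
Let $\theta_0:=\arctan(1/10)$, and let $\Pi$ be the hexagon formed by the
chords. We fix a small $\e>0$, then a small $\eta$ depending on $\e$, then
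$\bar r\le\min\{r_*,r_\eta/4,\e^2\}$, and finally $\delta:=\eta\bar r$.

Let $v$ be a vertex of $F$, and let $r=2^{-k}\bar r$ with $k\ge0$. By Lemma
\ref{lem:net} (i) and (iii), there is a sector $S_r$ of opening $2\pi/3$ at
$v$ such that, in $B_r(v)$, the set $F\sd S_r$ and the two edges of $F$ lie
within $C\eta r$ of the two sides of $S_r$. Let $\theta(r)$ be the angle
between the bisectors of $S_r$ and $\Pi$ at $v$. Then
$$\theta(\bar r)\le C\eta,\qquad|\theta(r)-\theta(r/2)|\le C\eta .$$
Let $r_v$ be the largest of these radii with $\theta(r)\ge\theta_0/2$, and
let $r_v:=0$ if there is none. For small $\eta$ we have
$\theta(r)\le2\theta_0/3$ whenever $r\ge r_v$.

It follows that, outside the discs $B_{r_v/4}(v)$, each edge $e$ lies in
$\overline{D_{\bar e}}$, and $F\sd\Pi$ lies in the union of the rhombi.
Hence $w_e$ vanishes outside the set stated in the proposition. Since
$\one_F-\one_\Pi=\sum_ew_e$ a.e., we also get $w_e=\one_F-\one_\Pi$ on
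$D_{\bar e}$ outside the discs $B_{r_v}(v)$. This proves the last assertion.

At each vertex with $r_v>0$, we use Lemma \ref{lem:sector} to replace $F$ by
$S_{r_v}$ in a disc of radius between $r_v/4$ and $r_v/2$. The resulting set
$E$ satisfies the hypotheses of Proposition \ref{prop:cell}. Put
$Y:=\sum_vr_v^{2-s}$, and note that $r_v^2\le\e r_v^{2-s}$. Then
$$
P_s(E)\le P_s(F)+\e Y,\qquad|E\sd F|\le C\e Y,\qquad
\sum_e|T(e)-T_{\bar e}(\omega_{\bar e})|\le C(\e+1-s)Y .
$$
In $B_{r_v/4}(v)$, the set $E$ is a sector whose sides make an angle of at
least $\theta_0/4$ with those of $\Pi$. By \eqref{Xlow}, this gives
$\sum_eX_{\bar e}\ge cY$. Finally,
$\alpha(F)^2\le\alpha(E)^2+2|E\sd F|$. So \eqref{face} follows from
Proposition \ref{prop:cell} if $\e$ and $1-s$ are small.
\end{proof}

\section{Optimality (preliminary observations)}\label{S4}

\subsection{The local case}

Let $b$ be a closed rectifiable curve of length $|b|$ and signed area $A$,
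divided into arcs $e$ by $n\ge2$ marked points, not necessarily distinct.
Let $x(e)$ be the signed area enclosed by $e$ and its reversed chord, and
let $\tau$ denote truncation to $[-\frac12,\frac12]$. We set
$$\Delta(b):=|b|+c_*\sum_e\tau(x(e))+0.0505\,(n-6)-2c_*\min\{1,A\}.$$
The following is Hales' hexagonal isoperimetric inequality
\cite[Theorem 4]{H}.

\begin{Theorem}\label{th:hales}
If $b$ is piecewise simple and $A\ge2\pi/(\sqrt3\,n^2)$, then
$\Delta(b)\ge0$. Equality holds only for the regular hexagon of unit area,
marked at its vertices.
\end{Theorem}

Dido's inequality $|x(e)|\le|e|^2/(2\pi)$ gives
$|\tau(x(e))|\le|e|/(2\sqrt\pi)$. Hence every arc satisfies
\begin{equation}\label{dido}
|e|+c_*\tau(x(e))\ge0.47\,|e| .
\end{equation}

\begin{Lemma}\label{lem:gap}
For every $\delta>0$ there is $\gamma\in(0,0.1)$ such that, if
$A\ge(1-\gamma)\,2\pi/(\sqrt3\,n^2)$, then either $\Delta(b)\ge\gamma$ or $b$
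is $\delta$-hexagonal.
\end{Lemma}

\begin{proof}
Take counterexamples with $\gamma\to0$. By \eqref{dido}, their lengths and
their numbers of marked points are bounded. Along a subsequence, $n$ is
constant and, after translations, the arcs converge uniformly when
parametrized with constant speed. The signed areas converge and the length
is lower semicontinuous. So the limit $b$ has $\Delta(b)\le0$ and
$A\ge2\pi/(\sqrt3n^2)$.

Replace each arc of $b$ by a circular arc or segment with the same endpoints
and the same $x(e)$. By the isoperimetric inequality, this does not increase
its length. By Theorem \ref{th:hales}, the new curve is the regular hexagon
and no length has decreased. So $b$ itself is the regular hexagon, which is a
contradiction.
\end{proof}

\subsection{A penalized problem on the torus}

Let $R\ge100$, let $\T:=\R^2/R\mathbb Z^2$, and let $Q$ be a fundamental
square. We identify subsets of $\T$ with periodic subsets of $\R^2$, and we
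put $L_\T(A,B):=L(A\cap Q,B)$ and $P_\T(E):=L_\T(E,E^c)$. Areas and $\alpha$
are now computed in $\T$. For $\kappa\in(0,\frac1{10})$ and a partition $u$
of $\T$, let
$$\cG(u):=\sum_a\big(P_\T(E_a)-P_s(H)\,g(E_a)\big),\qquad
g(E):=\min\{1,|E|\}\big(1+\kappa\,\alpha(E)^2\big).$$
Note that $|g(E)-g(E')|\le(1+3\kappa)|E\sd E'|$.

\begin{Lemma}\label{lem:exist}
Let $s$ be so close to $1$ that $P_s(H)\le4$. Then $\cG$ has a minimizer,
and its periodic extension is almost minimal.
\end{Lemma}

\begin{proof}
Since $\sum_ag(E_a)\le2R^2$, the sum $\sum_aP_\T(E_a)$ is bounded along a
minimizing sequence. Order the cells by decreasing area. As in Lemma
\ref{lem:flat}, (C) shows that $\sum_{a>k}|E_a|\to0$ as $k\to\infty$,
uniformly along the sequence. By the compact embedding of $W^{s,1}$ in $L^1$,
a subsequence converges in measure. The sum of the $g(E_a)$ converges, and
Fatou's lemma shows that the limit $u$ is a minimizer.

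Let $v$ differ from $u$ on a subset $A$ of a disc $B$ of radius at most $1$,
and repeat this change periodically. Then $P_s(H)\sum_ag(E_a)$ changes by at
most $11|A|$. The change of $\sum_aP_\T(E_a)$ differs from
$\cE(v;B)-\cE(u;B)$ by at most
$3\sum_{\lambda\in R\mathbb Z^2\setminus\{0\}}L(A,A+\lambda)\le|A|$. This
gives \eqref{am}.
\end{proof}

\section{Optimality (counting the defects and completion of the proofs)}
\label{S5}

\subsection{Counting the defects}

\begin{Proposition}\label{prop:torus}
There are $s_0<1$ and $\kappa>0$ such that $\cG\ge-C$ for all
$s\in(s_0,1)$ and all $R\ge100$.
\end{Proposition}

\begin{proof}
The constants are chosen in the following order. We take a small absolute
$r_*$, and a small $\delta$ given by Proposition \ref{prop:face}. We take
$\gamma$ from Lemma \ref{lem:gap}, applied with $\delta/2$. Next,
$\e\le c_1/4$ is a sufficiently small multiple of $\gamma$, and
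$\kappa:=\e$. Then $\eta$ is small depending on $\e$ and $\delta$, and
$\rho:=\min\{r_\eta/1000,\e^2\}$. Finally, $s_0$ is chosen close to $1$.
None of these depends on $R$.

Let $u$ be a minimizer of $\cG$. By Lemma \ref{lem:net}, its interface is a
finite trivalent graph in $\T$, possibly with closed edges that carry no
vertex. The closure of each face $F$ is a surface with boundary. Let $n(F)$
be its number of vertices and $\chi(F)\le1$ its Euler characteristic. If the
graph has $V$ vertices, then it has $3V/2$ edges with endpoints, and
$\sum_Fn(F)=3V$. Euler's formula on the torus gives
\begin{equation}\label{euler}
\sum_F\big(n(F)-6\chi(F)\big)=0 .
\end{equation}

\smallskip\noindent\emph{Step 1: polygonal approximation.}
By Lemma \ref{lem:net}, at scale $\rho$ each edge runs along a straight line
or ray, up to errors of size $C\eta\rho$. We may therefore inscribe in each
edge $e$ a polygonal line $\hat e$ with the same endpoints, whose segments
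$\sigma$ have length between $\rho$ and $3\rho$, so that each subarc lies
within $C\eta\rho$ of its segment. Consecutive segments meet at an angle of
$\pi+O(\eta)$, or $2\pi/3+O(\eta)$ at a vertex. By \eqref{flat}, the rhombi
$D_\sigma$ are pairwise disjoint. Let $\ell(F)$ be the total length of the
lines $\hat e$ with $e\subset\partial F$.

Let $D'_\sigma$ be $D_\sigma$ shrunk by the factor $1-\e/2$ about its
centre. Suppose that $\sigma\subset\hat e$ and that $e$ separates the faces
$F$ and $F'$. For small $\eta$, only these two faces meet $D'_\sigma$, and
they fill its two halves up to an area $C\eta\rho^2$. By (A) and scaling,
and since $\rho^{1-s}\to1$,
\begin{equation}\label{seg}
L(F\cap D'_\sigma,F'\cap D'_\sigma)\ge(1-\e)|\sigma| .
\end{equation}
In particular,
\begin{equation}\label{low}
P_\T(E_a)\ge(1-\e)\sum_{F\subset E_a}\ell(F).
\end{equation}

\smallskip\noindent\emph{Step 2: three kinds of faces.}
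For an edge with endpoints, we compute $x(\hat e)$ on a lift to the plane.
For a closed edge, we set $x(\hat e):=0$. Define
$$\Delta(F):=\ell(F)+c_*\sum_{e\subset\partial F}\tau(x(\hat e))
+0.0505\big(n(F)-6\chi(F)\big)-2c_*\min\{1,|F|\}.$$
We claim that each face is of one of the following kinds.
\begin{itemize}
\item \emph{Hexagonal:} $F$ is $\delta$-hexagonal, $\ell(F)<20$, and
$\Delta(F)\ge-C\e$.
\item \emph{Defective:} $\Delta(F)\ge c\gamma\,(1+\ell(F))$.
\item \emph{Exceptional:} $\ell(F)<20$ and $\Delta(F)\ge-5$. There is at
most one such face.
\end{itemize}
By \eqref{dido}, we always have $\Delta(F)\ge0.47\,\ell(F)-4.1$. So $F$ is
defective if $\ell(F)\ge20$.

Suppose that $\ell(F)<20$. Then each boundary curve of $F$ bounds a disc of
diameter at most $11$. If $F$ is the complement of these discs, then it
covers more than half of $\T$, and we call it exceptional. Otherwise $F$ is a
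planar domain, with an outer boundary curve $b$ and $m\ge0$ holes.

Let $n$ be the number of vertices on $b$. Let $\hat b$ be the corresponding
simple polygon, and let $A$ be its area. The polygon contains half of each
of its rhombi, so $A\ge c\rho|\hat b|$. The regions enclosed by $b$ and
$\hat b$ differ by an area of at most $C\eta\rho|\hat b|$. Hence
$|F|\le(1+\e)A$.

To check the area condition in Lemma \ref{lem:gap}, we use the merging
argument of \cite{H}. Let $F\subset E_a$, let $e\subset b$, and let $a'$ be
the label on the other side of $e$. Give the label $a'$ to $F$. Then
$\sum g$ decreases by at most $(1+5\kappa)\min\{1,|F|\}$, and $\sum P_\T$
changes by
$$2L_\T(F,E_a\setminus F)-2L_\T(F,E_{a'}).$$
By Lemma \ref{lem:net} (iii), the first term is at most
$C(1-s)\rho^{-s}|F|\le\e\min\{1,|F|\}$. By \eqref{seg} and the minimality of
$u$,
$$|\hat e|\le(1+C\e)\,c_*\min\{1,A\}.$$
On the other hand, the longest $\hat e$ has length at least
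$2\sqrt{\pi A}/\max\{n,1\}$. Since $c_*<2\sqrt\pi$, this forces $n\ge2$.
Since $c_*^2=2\sqrt3$, it also gives
$A\ge(1-C\e)\,2\pi/(\sqrt3n^2)$.

So Lemma \ref{lem:gap} applies to $\hat b$. Either $\Delta(\hat b)\ge\gamma$,
or $\hat b$ is $\delta/2$-hexagonal. In the second case $\Delta(\hat b)\ge0$
by Theorem \ref{th:hales}. Since $\chi(F)=1-m$, inequality \eqref{dido}
applied to the holes gives
$$\Delta(F)\ge\Delta(\hat b)+0.3\,m-C\e .$$
Thus $F$ is defective unless $m=0$ and $\hat b$ is $\delta/2$-hexagonal, and
in that case $F$ is hexagonal. The claim is proved.

\smallskip\noindent\emph{Step 3: comparison of the two corrections.}
Let $F$ be hexagonal, lifted to the plane, and let $e\subset\partial F$ join
$v$ to $v'$. With the radii of Proposition \ref{prop:face}, we claim that
\begin{equation}\label{comp}
|T(e)-c_*\tau(x(\hat e))|\le C\e+C(r_v^2+r_{v'}^2).
\end{equation}
For $s$ close to $1$, we have $|T(e)-c_*\int_{D_{\bar e}}\Omega_e|\le\e$, and
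$|D_{\bar e}|<1/2$. It therefore suffices to compare
$\int_{D_{\bar e}}\Omega_e$ with $x(\hat e)=\int w_{\hat e}$.

The winding numbers $w_e$ and $w_{\hat e}$ agree outside the
$C\eta\rho$-neighbourhood of $\hat e$. So, by Proposition \ref{prop:face},
$w_{\hat e}=\Omega_e\one_{D_{\bar e}}$ a.e.\ outside this neighbourhood and
the discs $B_{r_v}(v)$ and $B_{r_{v'}}(v')$. The total variation of
$w_{\hat e}$ is at most $2|\hat e|\le40$, so $\|w_{\hat e}\|_{L^2}\le C$ by
the Sobolev inequality. Hence the neighbourhood contributes at most
$C\sqrt\rho\le C\e$, and so does the disc at $v$ if $r_v\le\rho$.

If $r_v>\rho$, then \eqref{seg} and \eqref{upper} show that $\hat e$ has
length at most $Cr_v$ in $B_{2r_v}(v)$. Also, $w_{\hat e}$ vanishes on at
least half of this disc. The Poincar\'e inequality gives
$\int_{B_{r_v}(v)}|w_{\hat e}|\le Cr_v^2$. The same applies at $v'$, and
\eqref{comp} follows.

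\smallskip\noindent\emph{Step 4: summation.}
We call a nonempty cell $E_a$ \emph{regular} if it consists of a single
hexagonal face, and \emph{irregular} otherwise. For an oriented edge $e$,
let $t(e):=T(e)$ if both adjacent cells are regular, and let
$t(e):=c_*\tau(x(\hat e))$ otherwise. In both cases $t(e)$ changes sign when
$e$ is reversed. Together with \eqref{euler}, this gives
$\cG(u)=\sum_aG_a$, where
$$G_a:=P_\T(E_a)-P_s(H)g(E_a)+\sum_{F\subset E_a}
\Big(\sum_{e\subset\partial F}t(e)+0.0505\big(n(F)-6\chi(F)\big)\Big).$$
Put $M_a:=\sum_{F\subset E_a}(1+\ell(F))$, and let $M$ be the sum of the
$M_a$ over the irregular cells.

Let $E_a$ be irregular. By \eqref{low},
$$G_a\ge\sum_{F\subset E_a}\Delta(F)
+2c_*\Big(\sum_{F\subset E_a}\min\{1,|F|\}-\min\{1,|E_a|\}\Big)-C\e M_a .$$
The middle term is nonnegative. If $E_a$ contains $k\ge2$ hexagonal faces,
this term is at least $2c_*(0.9k-1)\ge k$. If $E_a$ contains at most one
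hexagonal face, then its other faces account for at least $M_a/22$. In both
cases Step 2 gives $G_a\ge(c\gamma-C\e)M_a$, up to an additive constant for
the cell that contains the exceptional face. Therefore
\begin{equation}\label{irr}
\sum_{E_a\text{ irregular}}G_a\ge(c\gamma-C\e)M-C .
\end{equation}

Now let $E_a$ be regular, and let $F$ be a lift of its face. Then
$$P_\T(E_a)=P_s(F)-\sum_{\lambda\in R\mathbb Z^2\setminus\{0\}}L(F,F+\lambda)
\ge P_s(F)-CR^{-2-s}.$$
Let $n_a$ be the number of edges that $E_a$ shares with irregular cells. We
apply \eqref{face}, and we use \eqref{comp} on these $n_a$ edges. The errors
$Cr_v^2$ are absorbed by $c_1r_v^{2-s}$, because $r_v\le r_*$. Also,
$\kappa P_s(H)\le c_1$. We obtain
$$G_a\ge-C\e\,n_a-CR^{-2-s}.$$
Each of the $n_a$ edges has $|\hat e|\ge1/2$, so $\sum_an_a\le2M$. There are
at most $2R^2$ regular cells. Adding these inequalities to \eqref{irr},
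$$\cG(u)\ge(c\gamma-C\e)M-C\ge-C,$$
by the choice of $\e$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{th:main}}

Intersection with a convex set does not increase $P_s$
\cite[Appendix B]{FFMMM}, and the right side of \eqref{main} is continuous
in $L^1$. So we may assume that all the $E_i$ lie in a square of side $D$.

For large $k$, place $k^2$ disjoint translates of this square in the torus
of side $R=k(D+10)$. Give a different label to each copy of each $E_i$, and
one more label to the rest of the torus. For this partition $u$, the sum
$\sum_aP_\T(E_a)$ is at most $k^2$ times the left side of \eqref{main}. The
sum $P_s(H)\sum_ag(E_a)$ is at least $k^2$ times the right side. By
Proposition \ref{prop:torus}, the difference between the two sides of
\eqref{main} is at least $-C/k^2$. We conclude by letting $k\to\infty$.
\qed

\subsection{Completion of the proofs of Theorem \ref{th:uniq} and
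Corollary \ref{cor}}

We may assume that every $P_s(E_i)$ is finite. Let $U:=\bigcup_iE_i$, so that
$$\sum_{\nu\in\Lambda\setminus\{0\}}L(U,U+\nu)=P_s(U)<\infty .$$
Fix a basis of $\Lambda$, and let $\Lambda_k$ be the set of lattice points
with both coordinates in $\{1,\dots,k\}$. By dominated convergence,
$$P_s(U+\Lambda_k)=\sum_{\nu\ne0}L(U,U+\nu)\,
\#\{\lambda\in\Lambda_k:\lambda+\nu\notin\Lambda_k\}=o(k^2).$$
We apply Theorem \ref{th:main} to the sets $E_i+\lambda$ with
$\lambda\in\Lambda_k$, divide by $k^2$, and let $k\to\infty$. This gives
$$\sum_{i=1}^NP_s(E_i)\ge P_s(H)\sum_{i=1}^N\big(1+\kappa\,\alpha(E_i)^2\big),$$
and the inequality of Theorem \ref{th:uniq} follows.

In the case of equality, $\alpha(E_i)=0$ for all $i$, so every cell is a
regular hexagon of unit area. In a tiling by such hexagons, no vertex can lie
in the interior of a side, since $\pi$ is not a multiple of $2\pi/3$. The
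tiling is therefore edge to edge, and it is the honeycomb. The converse is
clear.

For Corollary \ref{cor}, let $U$ be the union of the $N$ cells of the
honeycomb that are closest to the origin. Then $P(U)\le C\sqrt N$, and
$$P_s(U)=\frac12\int|U\sd(U+z)|\,K(z)\,dz
\le\frac12\int\min\{P(U)|z|,\,2N\}\,K(z)\,dz\le CN^{1-s/2}.$$
This gives the upper bound on $m_s(N)$. The other assertions follow from
\eqref{main}. \qed

\end{document}
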